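\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Hn}{\mathcal H_n}
\numberwithin{equation}{section}

\title{Strong convergence of random matrices in convex interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider tuples of Hermitian random matrices whose joint law is uniformly log-concave and invariant under signed permutations of the basis. We prove that no Hermitian polynomial in such matrices has isolated eigenvalues, so that convergence in distribution implies strong convergence. Neither the matrices nor their entries have to be independent, and the interaction need not be small or smooth. We deduce that every multi-matrix model with a uniformly convex polynomial potential converges strongly, that it is strongly asymptotically free from Wigner and deterministic matrices, and that its limit generates the $C^*$-algebra of a semicircular system.
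\end{abstract}

\section{Introduction}

Free probability describes the joint behaviour of several large random matrices by means of operators. The description has two levels: traces of polynomials govern the bulk of the spectrum, while norms of polynomials also see individual eigenvalues. We first fix the terminology, and refer to \cite{VDN,AGZ} for background.
\begin{itemize}
\item A $C^*$-probability space $(\mathcal A,\tau)$ is here a unital $C^*$-algebra with a faithful tracial state. For a tuple $x$ in $\mathcal A$, $C^*(x)$ and $W^*(x)$ are the unital $C^*$-algebra and the von Neumann algebra that it generates. A semicircular system is a tuple of free standard semicircular elements.
\item We write $\tr=\frac1n\Tr$. Tuples $X_n$ of $n\times n$ matrices converge to $x$ \emph{in distribution} if $\tr P(X_n)\to\tau(P(x))$ for every noncommutative polynomial $P$. They converge \emph{strongly} if in addition $\|P(X_n)\|\to\|P(x)\|$ for every $P$.
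\item $\Hn$ is the space of $n\times n$ Hermitian matrices. We set $|M|_p=(\tr|M|^p)^{1/p}$ and, for tuples, $|X|_2^2=\sum_j|X^{(j)}|_2^2$ and $\|X\|=\max_j\|X^{(j)}\|$. \emph{Lipschitz constants refer to $|\cdot|_2$ unless otherwise stated.}
\item $G_n$ is a tuple of independent G.U.E.\ matrices. Its density is proportional to $\exp(-n^2|X|_2^2/2)$.
\end{itemize}

Voiculescu \cite{V} proved that $G_n$ converges in distribution to a semicircular system, and Haagerup and Thorbj{\o}rnsen \cite{HT} proved that the convergence is strong. Their theorem was extended to real and symplectic Gaussian matrices \cite{S} and to Wigner matrices \cite{CD,A}. Deterministic matrices were added by Male \cite{M} in the Gaussian case, by Collins and Male \cite{CM} for Haar matrices, and by Belinschi and Capitaine \cite{BC} for Wigner matrices. Later methods reach random permutations \cite{BoC,CGTV} and Gaussian matrices with general covariance \cite{BBH,BKNPW}; see the survey \cite{vH}. These results concern polynomials in independent or jointly Gaussian matrices.

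Much less is known when the matrices interact. The basic example is the multi-matrix model with density proportional to $\exp(-n\Tr V(X))$. For small perturbations of the Gaussian potential, convergence in distribution was proved in \cite{GM}, and asymptotic expansions are available \cite{PS}. In this regime Guionnet and Shlyakhtenko \cite{GS2} showed that the limit generates the $C^*$-algebra of a semicircular system; see also \cite{JLS}. Information on operator norms was also obtained under reinforced, operator-theoretic notions of convexity \cite{GS1,DGS}, which make the Langevin dynamics contract in operator norm. Ordinary convexity of $\Tr V$ only gives a contraction in Hilbert--Schmidt norm. Under hypotheses of this type, Dabrowski \cite{D} and Jekel \cite{J1} proved convergence in distribution, and Jekel \cite{J2} identified the von Neumann algebra of the limit with a free group factor. To our knowledge, strong convergence and the identification of the $C^*$-algebra have remained open in this generality.

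In this paper we settle both questions. Strong convergence turns out to follow from log-concavity and a discrete symmetry alone. We consider two classes of models, with $r$ fixed.

\medskip\noindent$\bullet$ \textbf{Log-concave ensembles.} A sequence of random tuples $X_n=(X_n^{(1)},\dots,X_n^{(r)})$ satisfies (H) if the following conditions hold.
\begin{enumerate}
\item $X_n$ has a density proportional to $\exp(-n^2W_n)$ on $\Hn^r$, or on the subspace of real symmetric tuples. Here $W_n$ takes values in $]-\infty,+\infty]$, and $W_n-\frac c2|\cdot|_2^2$ is convex for some $c>0$ independent of $n$.
\item $(UX_n^{(j)}U^*)_{j\le r}$ has the law of $X_n$ for every signed permutation matrix $U$.
\item $\sup_{n,j}|\E\tr X_n^{(j)}|<\infty$.
\end{enumerate}
This allows, for instance, Wigner matrices with even uniformly log-concave entry distribution, coupled through a convex trace potential and conditioned on an invariant convex set.

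\medskip\noindent$\bullet$ \textbf{Convex matrix models.} Let $V$ be a self-adjoint polynomial in $r$ noncommuting self-adjoint variables. Let $b$ be the Euclidean norm of the vector of its coefficients of degree one. We say that $V$ satisfies (V) if there are $c>0$ and $R\in\,]R_0,+\infty]$, where
\[
R_0=\frac{2b}{c}+\frac{2\sqrt r+24}{\sqrt c},
\]
such that $X\mapsto\tr V(X)-c|X|_2^2$ is convex on $\{X\in\Hn^r:\|X\|\le R\}$ for every $n$. The associated law is
\[
d\mu_n^V(X)=Z_n^{-1}\,e^{-n\Tr V(X)}\,\mathbf 1_{\|X\|\le R}\,dX .
\]
The main case is $R=+\infty$, an example being $V=X_1^2+X_2^2+g(X_1^2+X_2^2)^3$ for any $g\geq0$. Finite values of $R$ cover all small polynomial perturbations of the Gaussian potential.

\medskip
We now state the results. No assumption is made on the joint law of the $X_n$ for different values of $n$.

\begin{theorem}\label{thm:main}
Assume \emph{(H)}.
\begin{enumerate}
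\item For every self-adjoint polynomial $P$ and every $\varepsilon>0$, there is $\delta>0$ with the following property. For all large $n$, with probability at least $1-e^{-\delta n}$, each eigenvalue of $P(X_n)$ lies within distance $\varepsilon$ of at least $\delta n$ eigenvalues, counted with multiplicity.
\item If $X_n$ converges in distribution to $x$, in probability, then almost surely it converges strongly to $x$.
\end{enumerate}
\end{theorem}

In the next statement, $Y_n$ is a tuple of independent normalized Wigner matrices satisfying the hypotheses of \cite[Theorem 1.2]{BC}. For instance, each $\sqrt n\,Y_n^{(j)}$ may be the corner of an infinite Hermitian array in which the diagonal entries, and $\sqrt2$ times the real and imaginary parts of the entries above the diagonal, are i.i.d., centred, with variance one and finite fourth moment.

\begin{theorem}\label{thm:free}
Assume \emph{(H)}, that the law of $X_n$ is invariant under simultaneous unitary conjugation, and that $X_n$ converges in distribution to $x$, in probability. Let $(Y_n)$ be independent of $(X_n)$, and let $A_n$ be a tuple of deterministic Hermitian matrices converging strongly to $a$. Then almost surely $(X_n,Y_n,A_n)$ converges strongly to $(x,y,a)$, where $y$ is a semicircular system and $x,y,a$ are free.
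\end{theorem}

\begin{theorem}\label{thm:gibbs}
Assume \emph{(V)}, and let $X_n$ have law $\mu_n^V$.
\begin{enumerate}
\item Almost surely, $X_n$ converges strongly to a tuple $x$ with deterministic distribution, and Theorem \ref{thm:free} applies to $X_n$.
\item There is a semicircular system $s=(s_1,\dots,s_r)$ such that $C^*(x)=C^*(s)$.
\end{enumerate}
\end{theorem}

Since $C^*(s)$ has no nontrivial projection (see \cite{HST}), the spectrum of every self-adjoint polynomial $P(x)$ is an interval. The spectrum of $P(X_n)$ converges to this interval in Hausdorff distance.

\begin{remark}\rm
The signs cannot be removed from (H), and log-concavity cannot be replaced by concentration of measure. Let $G_n$ be a single G.U.E.\ matrix and $u$ a unit vector. Then $G_n+3uu^*$ converges in distribution to a semicircular element, but not strongly. If $u$ has equal coordinates, its law is uniformly log-concave and permutation invariant. If $u$ is uniform on the sphere and independent of $G_n$, its law is unitarily invariant and has Gaussian concentration at the same scale as $G_n$.
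\end{remark}

\begin{remark}\rm
We obtain no rate of convergence, and deterministic matrices are not allowed inside the potential. For a general ensemble satisfying (H), the existence of a limit in distribution is a hypothesis; it always holds along subsequences.
\end{remark}

All three theorems rest on the following inequality. A map $F$ between spaces of tuples of matrices is called \emph{equivariant} if $F(UXU^*)=UF(X)U^*$ for every signed permutation matrix $U$. It is \emph{unitarily equivariant} if this holds for every unitary $U$.

\begin{lemma}\label{lem:key}
For every $d\ge1$ and $\varepsilon>0$, there is a constant $C(d,\varepsilon)$ such that, for every $n$ and every equivariant $L$-Lipschitz map $F:\Hn^d\to\Hn$,
\begin{equation}\label{eq:key}
\E\|F(G_n)\|\le C(d,\varepsilon)\,\big(\E|F(G_n)|_2^2\big)^{1/2}+\varepsilon L .
\end{equation}
\end{lemma}

The idea of the proof is as follows. The resolvent at a point close to an outlier is nearly a scalar plus a matrix of small rank. As a function of $G_n$ it has bounded Dirichlet energy, so it is well approximated by a polynomial of bounded degree in the entries. But an equivariant polynomial of bounded degree cannot be concentrated on a small proportion of its singular values. We use neither linearization nor an expansion in powers of $1/n$. In particular, for $X_n=G_n$ we get a new derivation of the theorem of \cite{HT} from that of \cite{V}.

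Several ingredients come from other contexts. Playing a low-degree approximation against a symmetry is a classical idea in the analysis of Boolean functions \cite{KKL,BK}. The polynomials of Section \ref{sec:low} are graph matrices in the sense of \cite{AMP}. The moving spectral parameter of Section \ref{sec:key} is close to the barrier of \cite{BSS}. Caffarelli's theorem is a standard means of transferring Gaussian inequalities; see for instance \cite{Mi}.

Section \ref{sec:transport} reduces the problem to functions of Gaussian matrices, and Section \ref{sec:not} collects notation. Sections \ref{sec:low} and \ref{sec:key} establish Lemma \ref{lem:key}. The three theorems are proved in Sections \ref{sec:main}, \ref{sec:free} and \ref{sec:gibbs}. An Appendix contains the standard facts that we use on concentration and on semicircular systems.

\section{Gaussian transport and truncation}\label{sec:transport}

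We use the theorems of Brenier \cite{Br} and Caffarelli \cite{Ca} in the following form; see also \cite{CP}. The contraction estimate is often stated for smooth potentials, and the general case follows by approximation.

\begin{theorem}\label{thm:caf}
Let $e^{-W}dx$ and $e^{-W'}dx$ be probability measures on a Euclidean space. There is an almost everywhere unique gradient $T$ of a convex function which pushes the first measure to the second. The corresponding map in the other direction is almost everywhere its inverse. If $\nabla W$ is $M$-Lipschitz and $W'-\frac c2|\cdot|^2$ is convex, then $T$ has a $\sqrt{M/c}$-Lipschitz version.
\end{theorem}

By uniqueness, $T$ commutes with every linear isometry that preserves both measures. Thus (H) implies the following property, with $d=r$ and $L=c^{-1/2}$.
\begin{itemize}
\item[(L)] There are $d$ and $L$, independent of $n$, and equivariant $L$-Lipschitz maps $F_n:\Hn^d\to\Hn^r$ such that $X_n$ has the law of $F_n(G_n)$. Moreover $\sup_{n,j}|\E\tr X_n^{(j)}|<\infty$.
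\end{itemize}
In the real symmetric case, we first take the entrywise real part of $G_n$, which is an equivariant orthogonal projection. If the law of $X_n$ is unitarily invariant, then $F_n$ is unitarily equivariant.

\emph{We shall prove Theorem \ref{thm:main} under the weaker assumption \emph{(L)}.}

\begin{remark}\rm
Property (L) is preserved by Lipschitz functional calculus and by products of bounded matrices. For real symmetric matrices it is also preserved by the entrywise maps $M\mapsto(n^{-1/2}\varphi(\sqrt nM_{ab}))_{a,b}$, with $\varphi$ odd and Lipschitz. Theorem \ref{thm:main} therefore applies to any fixed composition of these operations, with the same matrices reused at will. Compare \cite{FM}, which treats an odd entrywise function of a sample covariance matrix.
\end{remark}

Assume (L). The matrix $\E X_n^{(j)}$ commutes with all signed permutations, so it is scalar. By Lemma \ref{lem:net},
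\begin{equation}\label{eq:apriori}
\PP\Big(\|X_n\|>\max_j|\E\tr X_n^{(j)}|+8L\Big)\le re^{-n}.
\end{equation}
Let $\chi$ be the nearest point projection of $\R$ onto a fixed interval containing $[-K_0,K_0]$, where $K_0=\sup_{n,j}|\E\tr X_n^{(j)}|+8L$. A Lipschitz function on $\R$ acts on $\Hn$, by functional calculus, with the same Lipschitz constant. Hence, for each polynomial $P$, the map
\begin{equation}\label{eq:trunc}
F_n^P=P\big(\chi(F_n^{(1)}),\dots,\chi(F_n^{(r)})\big)
\end{equation}
is equivariant, and it is Lipschitz and bounded in operator norm uniformly in $n$. Outside an event of probability $re^{-n}$, we have $F_n^P(G_n)=P(F_n(G_n))$. Lemma \ref{lem:conc} now has two consequences.
\begin{itemize}
\item[(a)] If $\tr P(X_n)$ or $\|P(X_n)\|$ converges in probability to a constant, then the deviation probabilities are summable, and the convergence is almost sure. This remains true when $P$ also involves uniformly bounded deterministic matrices.
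\item[(b)] Every subsequence has a further subsequence along which $X_n$ converges in distribution almost surely. Indeed, we can make all the bounded sequences $\E\tr F_n^P(G_n)$ converge, and the GNS construction realizes the limit in a $C^*$-probability space.
\end{itemize}

\section{Notations}\label{sec:not}

\begin{itemize}
\item For $G_n\in\Hn^d$, set $g_{jab}=\sqrt n\,(\Re (G_n^{(j)})_{ab}+\Im (G_n^{(j)})_{ab})$, where $j\le d$ and $1\le a,b\le n$. These $dn^2$ coordinates are independent standard Gaussian variables. Conjugation by a permutation relabels the indices $a,b$. Conjugation by a diagonal matrix of signs $(\epsilon_a)$ multiplies $g_{jab}$ by $\epsilon_a\epsilon_b$.

\item A multi-index $\alpha=(\alpha_{jab})$ is viewed as a directed multigraph on $\{1,\dots,n\}$, with $\alpha_{jab}$ edges of colour $j$ from $a$ to $b$. The associated product $h_\alpha$ of normalized Hermite polynomials has degree equal to the number of edges. The $h_\alpha$ form an orthonormal basis of the Gaussian $L^2$ space.

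\item For $f:\Hn^d\to M_n(\C)$, let $\|f\|_{L^p}=(\E|f(G_n)|_p^p)^{1/p}$. These norms satisfy H\"older's inequality. We denote by $f_{\le K}$ the orthogonal projection of $f$ onto the polynomial maps of degree at most $K$ in the coordinates $g$. If $f$ is equivariant, or unitarily equivariant, then so is $f_{\le K}$.

\item For Lipschitz $f$, the Dirichlet energy is
\[
\mathcal E(f)=\E\sum_{j,a,b}\Big|\frac{\partial f}{\partial g_{jab}}\Big|_2^2=\frac1{n^2}\,\E\|Df(G_n)\|_{\rm HS}^2 .
\]
Here $\|Df\|_{\rm HS}$ is the Hilbert--Schmidt norm of the differential, as a real linear map between spaces normed by $|\cdot|_2$. The Hermite expansion gives
\begin{equation}\label{eq:tail}
\|f-f_{\le K}\|_{L^2}^2\le\mathcal E(f)/K .
\end{equation}
If $f$ is $L$-Lipschitz with values in $\Hn$, then $Df$ has rank at most $n^2$, so $\mathcal E(f)\le L^2$.

\item An event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$. Let $Z_n$ and $Z_n'$ be random tuples, bounded in norm by a constant with high probability. We write $Z'_n\prec Z_n$ if, for each $\varepsilon>0$, there is a tuple $p$ of noncommutative polynomials, independent of $n$, such that $\|Z_n'-p(Z_n)\|\le\varepsilon$ with high probability. This relation is transitive.
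\end{itemize}

\section{Equivariant polynomials of low degree}\label{sec:low}

The following lemma is the only step in the proof of Lemma \ref{lem:key} which uses the symmetry.

\begin{lemma}\label{lem:flat}
For all $d,K\ge1$, there is $C_0=C_0(d,K)$ such that, for every $n$ and every equivariant polynomial map $p:\Hn^d\to M_n(\C)$ of degree at most $K$,
\[
\|p\|_{L^4}\le C_0\|p\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Constants in this proof depend only on $d$ and $K$. Write
\[
p=\sum_{\alpha,a,b}c(\alpha,a,b)\,h_\alpha E_{ab},
\]
where the $E_{ab}$ are the matrix units. A change of signs multiplies $h_\alpha$ by $\prod_u\epsilon_u^{\deg_\alpha(u)}$, with loops counted twice in the degree, and multiplies $E_{ab}$ by $\epsilon_a\epsilon_b$. So if $c(\alpha,a,b)\ne0$ and $a\neq b$, the vertices of odd degree in $\alpha$ are exactly $a$ and $b$. Each connected component contains an even number of vertices of odd degree. Therefore
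\begin{equation}\label{eq:path}
\text{$a$ and $b$ are joined by a path in $\alpha$, ignoring orientations.}
\end{equation}

Equivariance under permutations shows that $c$ is constant on each orbit $O$ of triples $(\alpha,a,b)$. Thus $p=\sum_Oc_OM_O$, where
\[
M_O=\sum_{(\alpha,a,b)\in O}h_\alpha E_{ab}.
\]
The $M_O$ are orthogonal in $L^2$, and the number of orbits involved is bounded. It is therefore enough to prove the inequality for a single $M_O$ with $c_O\neq0$.

The vertex set of a triple $(\alpha,a,b)$ consists of $a$, $b$ and the endpoints of the edges of $\alpha$. Let $v\le2K+2$ be its cardinality for the triples in $O$. Every set of $v$ indices is the vertex set of such a triple, so
\begin{equation}\label{eq:second}
\|M_O\|_{L^2}^2=\frac{|O|}n\ge\frac1n\binom nv\ge v^{-v}n^{v-1}.
\end{equation}
Next,
\[
\E\Tr(M_OM_O^*)^2=\sum\E[h_{\alpha_1}h_{\alpha_2}h_{\alpha_3}h_{\alpha_4}],
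\]
where the sum runs over quadruples
\[
(\alpha_1,a,b),\quad(\alpha_2,a',b),\quad(\alpha_3,a',b'),\quad(\alpha_4,a,b')
\]
of elements of $O$. Let $V_1,\dots,V_4$ be their vertex sets. Each term is bounded by a constant. It vanishes unless every edge of each $\alpha_i$ also occurs in another $\alpha_{i'}$. For a nonzero term, every vertex of $V_1\cup\dots\cup V_4$ thus belongs to at least two of the sets $V_i$.

We claim that some vertex belongs to at least three of them. If $a=b$, then $a=b=a'=b'$ belongs to all four. Suppose that $a\ne b$ and that the claim fails. Each $u\in V_1$ then belongs to $V_{i(u)}$ for exactly one index $i(u)\ne1$, and we have $i(a)=4$ and $i(b)=2$. An edge of $\alpha_1$ occurs in another $\alpha_i$, so its two endpoints have the same value of $i(\cdot)$. This contradicts \eqref{eq:path}, and the claim follows.

Hence $|V_1\cup\dots\cup V_4|\le2v-1$, and there are at most $Cn^{2v-1}$ nonzero terms. Dividing by $n$, we get $\|M_O\|_{L^4}^4\le Cn^{2v-2}$. We conclude by \eqref{eq:second}.
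\end{proof}

We deduce an inequality of Nash type.

\begin{proposition}\label{prop:nash}
For every equivariant Lipschitz map $f:\Hn^d\to\Hn$ and every $K\ge1$,
\[
\|f\|_{L^2}^2\le C_0(d,K)^4\,\|f\|_{L^1}^2+\frac2K\,\mathcal E(f).
\]
\end{proposition}

\begin{proof}
By H\"older's inequality and Lemma \ref{lem:flat},
\[
\|f_{\le K}\|_{L^2}^2=\E\tr(f^*f_{\le K})\le\|f\|_{L^{4/3}}\|f_{\le K}\|_{L^4}\le C_0\|f\|_{L^{4/3}}\|f_{\le K}\|_{L^2}.
\]
Since $\|f\|_{L^{4/3}}^2\le\|f\|_{L^1}\|f\|_{L^2}$, it follows that
\[
\|f_{\le K}\|_{L^2}^2\le C_0^2\|f\|_{L^1}\|f\|_{L^2}\le\tfrac12C_0^4\|f\|_{L^1}^2+\tfrac12\|f\|_{L^2}^2 .
\]
Adding \eqref{eq:tail} and rearranging gives the result.
\end{proof}

\section{Proof of Lemma \ref{lem:key}}\label{sec:key}

\subsection{A resolvent with a moving spectral parameter}

Fix $a>0$. For $M\in\Hn$ with $\tr M=0$, let $z=z(M)$ be the unique real number such that
\begin{equation}\label{eq:z}
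z>\lambda_{\max}(M),\qquad\tr(z-M)^{-2}=a^{-2}.
\end{equation}
It depends smoothly on $M$, by the implicit function theorem. Jensen's inequality gives $a^{-2}\ge z^{-2}$, so $z\ge a$. Set
\[
Q=(z-M)^{-1},\qquad\psi(M)=a^2\big(Q-z^{-1}I_n\big).
\]
The map $\psi$ is unitarily equivariant.

\begin{lemma}\label{lem:psi}
For every traceless $M\in\Hn$:
\begin{enumerate}
\item $|\psi(M)|_1\le|M|_2$;
\item if $\lambda_{\max}(M)\ge2a$, then $|\psi(M)|_2\ge a/2$;
\item $\|D\psi(M)\|_{\rm HS}\le3n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\psi(M)=a^2z^{-1}MQ$ and $|Q|_2=1/a$. The Cauchy--Schwarz inequality and $z\ge a$ give 1. If $\lambda_{\max}(M)\ge2a$, then $z>2a$ and $|\psi(M)|_2\ge a^2(a^{-1}-z^{-1})\ge a/2$. This is 2.

Differentiating \eqref{eq:z} in a direction $E$, we find
\[
Dz(E)=\frac{\Tr(Q^3E)}{\Tr Q^3},\qquad D\psi(E)=a^2QEQ-a^2\big(Q^2-z^{-2}I_n\big)Dz(E).
\]
If $q_1,\dots,q_n>0$ are the eigenvalues of $Q$, the map $E\mapsto a^2QEQ$ on $\Hn$ has eigenvalues $a^2q_iq_j$. Its Hilbert--Schmidt norm is therefore $a^2\Tr Q^2=n$. The second term of $D\psi$ has rank at most one, and its norm is at most
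\[
a^2\Big((\Tr Q^4)^{1/2}+\sqrt n\,z^{-2}\Big)\frac{(\Tr Q^6)^{1/2}}{\Tr Q^3}\le a^2\Tr Q^2+\sqrt n\le2n .
\]
This proves 3.
\end{proof}

\subsection{From the resolvent to the norm}

By homogeneity we may take $L=1$. Let $\sigma=\|F\|_{L^2}$ and $F_0=F-(\tr F)I_n$. The map $F_0$ is equivariant and $1$-Lipschitz, with $\|F_0\|_{L^2}\le\sigma$.

The map $f=\psi\circ F_0$ is equivariant and Lipschitz. Since $DF_0$ is almost everywhere a contraction, the chain rule and Lemma \ref{lem:psi} give $\mathcal E(f)\le9$. The same lemma gives
\[
\|f\|_{L^1}\le\sigma,\qquad\|f\|_{L^2}^2\ge\frac{a^2}4\,\PP\big(\lambda_{\max}(F_0(G_n))\ge2a\big).
\]
Fix $K\geq1$ and choose $a^2=8(C_0^4\sigma^2+18/K)$. Proposition \ref{prop:nash} then yields
\[
\PP\big(\lambda_{\max}(F_0(G_n))\ge2a\big)\le\tfrac12 .
\]
By Lemma \ref{lem:conc}, the variance of $\lambda_{\max}(F_0(G_n))$ is at most $1/n$. Its expectation is therefore at most $2a+\sqrt{2/n}$. The same bound holds for $-F_0$. As $F_0$ is traceless, $\|F_0\|\le\lambda_{\max}(F_0)+\lambda_{\max}(-F_0)$. Using $\E|\tr F(G_n)|\le\sigma$ and $a\le3C_0^2\sigma+12/\sqrt K$, we obtain
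\[
\E\|F(G_n)\|\le(1+12C_0^2)\,\sigma+\frac{48}{\sqrt K}+\frac3{\sqrt n}.
\]
Take $K$ such that $48/\sqrt K\le\varepsilon/2$. This proves \eqref{eq:key} for $n\ge36/\varepsilon^2$. For smaller $n$, it follows from $\|F\|\le\sqrt n\,|F|_2$. \hfill$\Box$

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Assume (L), and let $P$ be self-adjoint. For the first assertion, we may replace $P(X_n)$ by the truncated matrix $M_n=F_n^P(G_n)$ of \eqref{eq:trunc}. Its spectrum lies in a fixed compact interval. Choose a finite set $\mathcal T\subset\R$ such that every point of this interval is within $\varepsilon/4$ of $\mathcal T$. For $t\in\mathcal T$, set
\[
\varphi_t(u)=\big(\varepsilon/2-|u-t|\big)_+ .
\]
The matrices $\varphi_t(M_n)$ are equivariant functions of $G_n$, with Lipschitz constants bounded uniformly in $n$. By Lemma \ref{lem:key}, there is $\sigma_0>0$, independent of $n$ and $t$, such that
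\[
\E\tr\varphi_t(M_n)^2\le\sigma_0^2\quad\Longrightarrow\quad\E\|\varphi_t(M_n)\|\le\varepsilon/8 .
\]
Apply Lemma \ref{lem:conc} to $\|\varphi_t(M_n)\|$ when the condition on the left holds, and to $\tr\varphi_t(M_n)^2$ otherwise. Outside an event of exponentially small probability, we find that every $t\in\mathcal T$ satisfies
\begin{equation}\label{eq:dich}
\|\varphi_t(M_n)\|<\varepsilon/4\qquad\text{or}\qquad\tr\varphi_t(M_n)^2\ge\sigma_0^2/2 .
\end{equation}
Let $\lambda$ be an eigenvalue of $M_n$, and pick $t\in\mathcal T$ with $|\lambda-t|\le\varepsilon/4$. Then $\varphi_t(\lambda)\ge\varepsilon/4$, so the second alternative holds in \eqref{eq:dich}. Hence the support of $\varphi_t$ contains at least $2\sigma_0^2n/\varepsilon^2$ eigenvalues. This support lies in $[\lambda-\varepsilon,\lambda+\varepsilon]$, which proves the first assertion.

Suppose now that $X_n$ converges in distribution to $x$, in probability. By (a) in Section \ref{sec:transport}, the convergence is almost sure. The proportion of eigenvalues of $P(X_n)$ at distance at least $\varepsilon$ from the spectrum of $P(x)$ therefore tends to $0$. By the first assertion and the Borel--Cantelli lemma, almost surely for all large $n$, no eigenvalue is at distance $2\varepsilon$ or more from this spectrum. Applying this to $P^*P$, for an arbitrary polynomial $P$, gives
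\[
\limsup_n\|P(X_n)\|\le\|P(x)\|\quad\text{almost surely}.
\]
The inequality $\liminf_n\|P(X_n)\|\ge\|P(x)\|$ follows from convergence in distribution, because $\tau$ is faithful. Considering polynomials with coefficients in $\mathbb Q+i\mathbb Q$, we can choose a single null set for all $P$. \hfill$\Box$

\section{Proof of Theorem \ref{thm:free}}\label{sec:free}

\subsection{Approximation by noncommutative polynomials}

\begin{proposition}\label{prop:approx}
Let $F_n:\Hn^d\to\Hn^r$ be unitarily equivariant maps as in \emph{(L)}. Every subsequence has a further subsequence along which:
\begin{enumerate}
\item $(G_n,F_n(G_n))$ converges strongly, almost surely, to a tuple $(s,y)$, where $s$ is a semicircular system and $y_1,\dots,y_r\in C^*(s)$;
\item $F_n(G_n)\prec G_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
The tuple $(G_n,F_n(G_n))$ satisfies (L). By (b) in Section \ref{sec:transport} and Theorem \ref{thm:main}, it converges strongly along a further subsequence to some $(s,y)$. By \cite{V}, $s$ is a semicircular system. Assertion 2 follows from assertion 1, since $\|F_n(G_n)-p(G_n)\|\to\|y-p(s)\|$. It remains to prove that each component of $y$ lies in $C^*(s)$, and we may assume that $r=1$.

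\medskip\noindent\textbf{Step 1: $y\in W^*(s)$.} The map $(F_n)_{\le K}$ is a unitarily equivariant polynomial of degree at most $K$. By the first fundamental theorem for matrix invariants \cite{P}, it is a linear combination of maps
\[
X\mapsto\Tr(w_1(X))\cdots\Tr(w_l(X))\,w_0(X),
\]
where $w_0,\dots,w_l$ are words of total length at most $K$. In particular, $(F_n)_{\le K}(G_n)$ lies in the linear span of the matrices $w(G_n)$, where $w$ has length at most $K$. Let $\Delta_n$ be the $|\cdot|_2$-distance from $F_n(G_n)$ to this span. By \eqref{eq:tail}, $\E\Delta_n^2\le L^2/K$.

The words $w(s)$ are linearly independent, so their Gram matrix is invertible. Hence $\Delta_n$ converges almost surely to the $L^2(\tau)$-distance from $y$ to their span. By Fatou's lemma, this distance is at most $L/\sqrt K$. Since $K$ is arbitrary, $y\in W^*(s)$.

\medskip\noindent\textbf{Step 2: $y\in C^*(s)$.} Fix $t\in\,]0,\pi/2[$. Write $G_n=\cos t\,G_n'+\sin t\,G_n''$, where $G_n'$ and $G_n''$ are independent copies of $G_n$, and set
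\[
F_n'(G_n')=\E\big[F_n(G_n)\mid G_n'\big].
\]
The maps $F_n'$ satisfy the hypotheses of the proposition. Given $G_n'$, the matrix $F_n(G_n)$ is an $(L\sin t)$-Lipschitz function of $G_n''$. Lemma \ref{lem:net} shows that
\[
\|F_n(G_n)-F_n'(G_n')\|\le8L\sin t
\]
with high probability.

Along a further subsequence, $(G_n',G_n'',F_n(G_n),F_n'(G_n'))$ converges in distribution to a tuple $(s',s'',y,y')$. Here $(s',s'')$ is a semicircular system, and $(s,y)$ has the same distribution as before if we put $s=\cos t\,s'+\sin t\,s''$. We have $\|y-y'\|\le8L\sin t$, and $y'\in W^*(s')$ by Step 1. Conditional expectations are contractions for the operator norm, so
\[
\|y-E_{W^*(s')}(y)\|\le16L\sin t .
\]
By Lemma \ref{lem:semi}(2), there is a polynomial $q$ such that $\|y-q(s')\|\le17L\sin t$.

Finally, $s'=\cos t\,s+\sin t\,\tilde s$, where $\tilde s=\sin t\,s'-\cos t\,s''$ is free from $s$. Apply $E_{W^*(s)}$. It fixes $y$ and, by Lemma \ref{lem:semi}(1), sends $q(s')$ to a polynomial in $s$. The distance from $y$ to $C^*(s)$ is thus at most $17L\sin t$, and we let $t\to0$.
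\end{proof}

\subsection{From Proposition \ref{prop:approx} to Theorem \ref{thm:free}}

By \cite[Theorem 1.2]{BC}, almost surely $B_n=(Y_n,A_n)$ converges strongly to $(y,a)$, where $y$ is a semicircular system free from $a$. We condition on $(Y_n)$ and treat $B_n$ as deterministic. By (a) in Section \ref{sec:transport}, it is enough to prove convergence in probability of the trace and the norm of $P(X_n,B_n)$, for each $P$. For this, it suffices to find in every subsequence a further subsequence along which they converge to the required limits.

Write $X_n=F_n(G_n)$ with $F_n$ unitarily equivariant, and extract a subsequence as in Proposition \ref{prop:approx}. Then $x$ is realized in $C^*(s)$. For $0<\varepsilon<1$, there is a tuple $p$ of polynomials such that $\|x-p(s)\|\le\varepsilon$ and, with high probability, $\|X_n-p(G_n)\|\le\varepsilon$.

By \cite{M}, $(G_n,B_n)$ converges strongly to $(s,y,a)$, with $s$ free from $(y,a)$. In particular $x$ is free from $(y,a)$, and the trace and norm of $P(p(G_n),B_n)$ converge to those of $P(p(s),y,a)$. Replacing $p(G_n)$ by $X_n$, and $p(s)$ by $x$, changes these quantities by at most $C\varepsilon$, with $C$ independent of $\varepsilon$. The theorem follows. \hfill$\Box$

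\section{Proof of Theorem \ref{thm:gibbs}}\label{sec:gibbs}

We endow $\Hn^r$ with the scalar product $\langle X,Y\rangle=\sum_j\tr X^{(j)}Y^{(j)}$. The gradient of $\tr V$ is the cyclic gradient $\mathcal DV$. It is a tuple of polynomials which does not depend on $n$, and $|\mathcal DV(0)|_2=b$. Let $\gamma_n$ be the law of $r$ independent G.U.E.\ matrices.

\subsection{Modification of the potential}

Put $R_1=\min(R,R_0+1)$ and $\mathcal B=\{X\in\Hn^r:\|X\|\le R_1\}$. The next lemma uses the usual construction of smooth convex interpolation; compare \cite{THG}.

\begin{lemma}\label{lem:ext}
There are a constant $M\ge c$, independent of $n$, and unitarily invariant functions $W_n$ on $\Hn^r$ such that $W_n=\tr V$ on $\mathcal B$, $W_n-\frac c2|\cdot|_2^2$ is convex, and $\nabla W_n$ is $M$-Lipschitz.
\end{lemma}

\begin{proof}
Let $u=\tr V-\frac c2|\cdot|_2^2$. On $\mathcal B$, its gradient is $M_0$-Lipschitz for some $M_0$ independent of $n$. With $M_1=M_0^2/c$, hypothesis (V) gives, for $X,Y\in\mathcal B$,
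\begin{equation}\label{eq:interp}
u(Y)-u(X)-\langle\nabla u(X),Y-X\rangle\ge\frac c2|Y-X|_2^2\ge\frac{|\nabla u(Y)-\nabla u(X)|_2^2}{2M_1}.
\end{equation}
Define
\[
u^\sharp(Z)=\sup_{Y\in\mathcal B}\Big\{\langle Z,Y\rangle-u(Y)+\frac{|Z-\nabla u(Y)|_2^2}{2M_1}\Big\}.
\]
The function $u^\sharp-|\cdot|_2^2/(2M_1)$ is convex. The Legendre transform $\tilde u$ of $u^\sharp$ is therefore convex, with $M_1$-Lipschitz gradient. For $X\in\mathcal B$ we have $u^\sharp(Z)\ge\langle Z,X\rangle-u(X)$, and \eqref{eq:interp} shows that equality holds at $Z=\nabla u(X)$. Hence $\tilde u=u$ on $\mathcal B$. We take $W_n=\tilde u+\frac c2|\cdot|_2^2$ and $M=M_1+c$.
\end{proof}

Let $\nu_n$ be the probability measure with density proportional to $e^{-n^2W_n}$, and let $X$ have law $\nu_n$. Integration by parts gives $\E\langle X,\nabla W_n(X)\rangle=r$. Since $\langle X,\nabla W_n(X)\rangle\ge c|X|_2^2-b|X|_2$, we get
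\begin{equation}\label{eq:m}
(\E|X|_2^2)^{1/2}\le m:=\sqrt{r/c}+b/c .
\end{equation}
Note that $R_0=2m+24/\sqrt c$. Thus $\nu_n$ satisfies (H), and \eqref{eq:apriori} shows that $\|X\|\le R_0$ with probability at least $1-re^{-n}$.

The measure $\mu_n^V$ also satisfies (H). If $R=+\infty$, the argument just given applies to it. If $R<+\infty$, Lemma \ref{lem:ext} holds equally with $R_1=R$, and we make this choice from now on. In both cases, $\mu_n^V$ and $\nu_n$ give $\mathcal B$ probability at least $1-re^{-n}$, and they coincide after conditioning on $\mathcal B$. Their total variation distance is at most $2re^{-n}$, so we may work with $\nu_n$.

By Theorem \ref{thm:caf}, there are mutually inverse, unitarily equivariant maps $T_n$ and $S_n$ such that
\begin{equation}\label{eq:TS}
(T_n)_*\gamma_n=\nu_n,\qquad\operatorname{Lip}(T_n)\le c^{-1/2},\qquad\operatorname{Lip}(S_n)\le M^{1/2}.
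\end{equation}

\subsection{Hamiltonian dynamics}

Consider the equation
\begin{equation}\label{eq:ham}
\ddot X(t)=-\nabla W_n(X(t)),\qquad X(0)=X,\quad\dot X(0)=\Gamma .
\end{equation}
For a small $\theta>0$, independent of $n$, set $\Phi(X,\Gamma)=X(\theta)$ and $\Psi(X,\Gamma)=\dot X(\theta)$. The map $(\Phi,\Psi)$ is a unitarily equivariant bijection. It preserves Lebesgue measure and the energy $W_n(X)+\frac12|\Gamma|_2^2$, hence it preserves $\nu_n\otimes\gamma_n$. The first part of the next lemma is the contraction property of Hamiltonian Monte Carlo; see \cite{MS}.

\begin{lemme}
\end{lemme}
\begin{lemma}\label{lem:ham}
For $\theta$ small enough, the following holds, with $\rho=(1-c\theta^2/2)^{1/2}<1$.
\begin{enumerate}
\item $|\Phi(X,\Gamma)-\Phi(X',\Gamma')|_2\le\rho|X-X'|_2+2\theta|\Gamma-\Gamma'|_2$.
\item On $\{\|X\|\le R_0,\ \|\Gamma\|\le8\}$, the map $(\Phi,\Psi)$ and its inverse are limits of tuples of noncommutative polynomials, in operator norm, uniformly in $(X,\Gamma)$ and $n$.
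\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $\theta^2\le c/(64M^2)$, and let $D(t)$ be the difference of two solutions. Then $|\ddot D|_2\le M|D|_2$ and $\langle\ddot D,D\rangle\le-c|D|_2^2$. Integrating the first inequality twice gives
\[
\sup_{[0,\theta]}|D|_2\le2\big(|D(0)|_2+\theta|\dot D(0)|_2\big).
\]
This is the required bound when $D(0)=0$. When $\dot D(0)=0$ and $|D(0)|_2=1$, it gives $|\dot D|_2\le2M\theta$ and $|D|_2\ge1-M\theta^2\ge3/4$ on $[0,\theta]$. Therefore
\[
\frac{d^2}{dt^2}|D|_2^2\le8M^2\theta^2-\frac98c\le-c,
\]
and $|D(\theta)|_2\le\rho$. The first assertion follows by homogeneity of these estimates and the triangle inequality.

On $\mathcal B$, the polynomial map $\mathcal DV$ is bounded and Lipschitz for the operator norm, uniformly in $n$. Let $\|X\|\le R_0$ and $\|\Gamma\|\le8$. For $\theta$ small enough, the Picard iteration for
\[
X(t)=X+t\Gamma-\int_0^t(t-u)\,\mathcal DV(X(u))\,du,\qquad|t|\le\theta,
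\]
stays in a ball of fixed radius smaller than $R_1$. It converges there geometrically in operator norm, together with its time derivative. Since $\nabla W_n=\mathcal DV$ on this ball, the limit solves \eqref{eq:ham}. The iterates are polynomials in $(X,\Gamma)$, which proves the second assertion.
\end{proof}

We omit the index $n$ from the following notation. Let $Z,\Gamma_1,\Gamma_2,\dots$ be independent with law $\gamma_n$, and define
\[
\xi_0=T_n(Z),\qquad\xi_k=\Phi(\xi_{k-1},\Gamma_k),\qquad\Gamma_k'=\Psi(\xi_{k-1},\Gamma_k).
\]
By induction on $k$,
\begin{equation}\label{eq:indep}
(\xi_k,\Gamma_1',\dots,\Gamma_k')\ \text{ has law }\ \nu_n\otimes\gamma_n^{\otimes k}.
\end{equation}
By Lemma \ref{lem:ham}(1), $\xi_k$ is $\rho^k$-Lipschitz as a function of $\xi_0$. As a function of $(\Gamma_1,\dots,\Gamma_k)$, its Lipschitz constant is at most
\begin{equation}\label{eq:lip}
2\theta(1-\rho^2)^{-1/2}\le3/\sqrt c .
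\end{equation}

\subsection{Convergence}

Let $\xi_k^0$ be defined by the same recursion, started from $\xi_0^0=0$. Then $|\xi_k-\xi_k^0|_2\le\rho^k|\xi_0|_2$, so $\E|\xi_k^0|_2\le2m$ by \eqref{eq:m}. From \eqref{eq:apriori} and \eqref{eq:lip}, we get $\|\xi_k^0\|\le R_0$ with high probability, for each fixed $k$. Similarly $\|\Gamma_k\|\le8$ with high probability. Lemma \ref{lem:ham}(2) and an induction now show that
\[
\xi_k^0\prec(\Gamma_1,\dots,\Gamma_k).
\]
By \cite{V}, for each polynomial $P$ and each $k$, $\tr P(\xi_k^0)$ converges in probability to a constant as $n\to\infty$. Moreover, with high probability,
\[
|\tr P(\xi_k)-\tr P(\xi_k^0)|\le C\rho^k,
\]
where $C$ does not depend on $k$. Since $\xi_k$ has law $\nu_n$ for every $k$, these constants form a Cauchy sequence, and $\tr P(X_n)$ converges in probability to its limit. The first assertion of Theorem \ref{thm:gibbs} follows from Theorem \ref{thm:main}.

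\subsection{Identification of the $C^*$-algebra}

Apply Proposition \ref{prop:approx} to $T_n$. Along a subsequence, $(Z,T_n(Z))$ converges strongly to $(s,x)$, where $s$ is a semicircular system and $C^*(x)\subset C^*(s)$. We prove the reverse inclusion.

Fix $k$, and put $\Lambda=\sqrt{M/c}$. By \eqref{eq:TS} and \eqref{eq:lip}, the tuple $S_n(\xi_k)$ is $\Lambda\rho^k$-Lipschitz in $Z$ and $3\Lambda$-Lipschitz in $(\Gamma_1,\dots,\Gamma_k)$. Define
\[
F_n(\Gamma_1,\dots,\Gamma_k)=\E\big[S_n(\xi_k)\mid\Gamma_1,\dots,\Gamma_k\big].
\]
By Lemma \ref{lem:net}, applied conditionally, we have with high probability
\[
\|S_n(\xi_k)-F_n(\Gamma_1,\dots,\Gamma_k)\|\le8\Lambda\rho^k .
\]
The map $F_n$ is unitarily equivariant, $3\Lambda$-Lipschitz and centred. Along a further subsequence, Proposition \ref{prop:approx} gives
\[
F_n(\Gamma_1,\dots,\Gamma_k)\prec(\Gamma_1,\dots,\Gamma_k).
\]

We now run the dynamics backwards. Each pair $(\xi_i,\Gamma_i')$ has law $\nu_n\otimes\gamma_n$, so it lies in the set of Lemma \ref{lem:ham}(2) with high probability. Hence $(\xi_{i-1},\Gamma_i)\prec(\xi_i,\Gamma_i')$, and by induction
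\[
(\Gamma_1,\dots,\Gamma_k)\prec(\xi_k,\Gamma_1',\dots,\Gamma_k').
\]
Combining the last three displays, we find a tuple $q$ of polynomials such that, with high probability,
\[
\|S_n(\xi_k)-q(\xi_k,\Gamma_1',\dots,\Gamma_k')\|\le9\Lambda\rho^k .
\]
By \eqref{eq:indep}, the pair $(S_n(\xi_k),\xi_k)$ has the law of $(Z,T_n(Z))$ and is independent of the G.U.E.\ matrices $\Gamma_i'$. By asymptotic freeness \cite[Theorem 5.4.5]{AGZ}, the whole family converges in distribution to $(s,x,s')$, where $s'$ is a semicircular system free from $(s,x)$. It follows that $\|s-q(x,s')\|\le9\Lambda\rho^k$.

Apply the conditional expectation onto $W^*(s,x)$. By Lemma \ref{lem:semi}(1), each $s_j$ is within $9\Lambda\rho^k$ of a polynomial in $x$. Letting $k\to\infty$, we obtain $C^*(s)\subset C^*(x)$. \hfill$\Box$

\section{Appendix}

\subsection{Concentration estimates}

The first lemma is Gaussian concentration \cite{L} in our normalization.

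\begin{lemma}\label{lem:conc}
If $u:\Hn^d\to\R$ is $\Lambda$-Lipschitz, then $\operatorname{Var}u(G_n)\le\Lambda^2/n^2$ and
\[
\PP\big(|u(G_n)-\E u(G_n)|\ge t\big)\le2\exp\Big(-\frac{n^2t^2}{2\Lambda^2}\Big).
\]
\end{lemma}

Since $\|M\|\le\sqrt n\,|M|_2$, this applies with $\Lambda=L\sqrt n$ to the norm of an $L$-Lipschitz map $F$. If $F$ is Hermitian, it also applies to its largest eigenvalue and to $v^*Fv$ for a unit vector $v$. The following consequence is well known and is also used in \cite{J1,J2}. It requires no symmetry.

\begin{lemma}\label{lem:net}
If $F:\Hn^d\to\Hn$ is $L$-Lipschitz, then
\[
\PP\big(\|F(G_n)-\E F(G_n)\|>8L\big)\le e^{-n}.
\]
\end{lemma}

\begin{proof}
The unit sphere of $\C^n$ has a $\frac14$-net with at most $81^n$ points. The norm of a Hermitian matrix $M$ is at most twice the maximum of $|v^*Mv|$ over this net. By Lemma \ref{lem:conc}, the probability is at most $2\cdot81^ne^{-8n}\le e^{-n}$.
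\end{proof}

\subsection{Semicircular systems}

We write $E_{\mathcal N}$ for the trace-preserving conditional expectation onto a von Neumann subalgebra $\mathcal N$.

\begin{lemma}\label{lem:semi}
\begin{enumerate}
\item Let $y$ be a self-adjoint tuple in $\mathcal N$, and let $s'$ be a semicircular system free from $\mathcal N$. For each polynomial $q$, the element $E_{\mathcal N}(q(y,s'))$ is a polynomial in $y$.
\item Let $(s',s'')$ be a semicircular system of $2d$ elements, and let $s=\cos t\,s'+\sin t\,s''$ with $0<t<\pi/2$. Then $E_{W^*(s')}$ maps $W^*(s)$ into $C^*(s')$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Write $q(y,s')$ as a linear combination of $1$ and of alternating products of centred polynomials in $y$ and centred polynomials in $s'$. By freeness, the products containing a factor of the second kind are orthogonal to $\mathcal N$. The remaining terms are polynomials in $y$.

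2. Identify $L^2(W^*(s',s''))$ with the full Fock space over $\C^{2d}$ \cite{VDN}. Then $E_{W^*(s')}$ is the second quantization of the orthogonal projection onto the span of $s'$. On the span of $s$, this projection has norm $\cos t$. For $y\in W^*(s)$, the component $y_k$ of degree $k$ of $E_{W^*(s')}(y)$ is therefore a polynomial in $s'$, with $\|y_k\|_{L^2(\tau)}\le(\cos t)^k\|y\|_{L^2(\tau)}$. The Haagerup--Bo\.zejko inequality (see \cite{BS}) states that $\|y_k\|\le(k+1)\|y_k\|_{L^2(\tau)}$. So $\sum_ky_k$ converges in operator norm.
\end{proof}

\end{document}
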